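\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\Xf}{X_{\rm far}}
\newcommand{\Xn}{X_{\rm near}}

\title[Gaussian bounds in the Boltzmann equation without cutoff]{Gaussian upper bounds and optimal appearance of exponential tails in the Boltzmann equation without cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
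We study the spatially inhomogeneous Boltzmann equation without cutoff on the torus, under a priori bounds on the local mass, energy and entropy. In this setting Imbert, Mouhot and Silvestre proved pointwise polynomial decay in velocity, and asked whether exponential and Gaussian bounds hold. We prove that Gaussian upper bounds propagate uniformly in time, and that stretched exponential bounds propagate with no loss of rate. For hard potentials, pointwise exponential decay of order $\min\{\gamma/(1-s),2\}$ appears instantly, and this order is optimal. The results cover all hard and moderately soft potentials, and very soft potentials under an additional $L^\infty$ bound. When $\gamma+2s\in[0,2]$ we also remove the qualitative decay assumption on the solution. Boundedness suffices if $\gamma\le0$. If $\gamma>0$, the exact additional condition is that the total energy does not increase.
\end{abstract}

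\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann equation}

A dilute gas in the periodic box $\T^d$, $d\ge2$, is described by a density $f(t,x,v)\ge0$ that solves
\begin{equation}\label{e:boltz}
\partial_tf+v\cdot\nabla_xf=Q(f,f),
\end{equation}
where
\[
Q(f,h)(v)=\int_{\R^d}\int_{\mathbb S^{d-1}}\big[f(v'_*)h(v')-f(v_*)h(v)\big]\,|v-v_*|^\gamma\, b(\cos\theta)\dd\sigma\dd v_* .
\]
Here $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma$, $v'_*=v+v_*-v'$, and $\theta$ is the angle between $v-v_*$ and $\sigma$. We use the non-cutoff kernels of \cite{IMS}:
\begin{equation}\label{e:b}
b(\cos\theta)=(\sin\theta/2)^{-(d-1)-2s}(\cos\theta/2)^{\gamma+2s+1}\,\tilde b(\cos\theta),\qquad \gamma\in(-d,2],\quad s\in(0,1),
\end{equation}
with $\tilde b$ smooth and bounded between two positive constants. Throughout the paper,
\[
\kappa:=\gamma+2s .
\]
The potential is called \emph{hard} if $\gamma>0$, \emph{moderately soft} if $\gamma\le0\le\kappa$, and \emph{very soft} if $\kappa<0$. A repulsive force $r^{-\alpha}$ in dimension three gives $s=1/(\alpha-1)$ and $\gamma=1-4s$.

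\subsection{The question at hand}

We assume that, for all $(t,x)$,
\begin{equation}\label{e:hydro}
0<m_0\le\int f\dd v\le M_0,\qquad \int f|v|^2\dd v\le E_0,\qquad \int f\ln f\dd v\le H_0 .
\end{equation}
Under \eqref{e:hydro} and for $\kappa\in[0,2]$, Imbert, Mouhot and Silvestre \cite{IMS} proved that bounds $f\lesssim(1+|v|)^{-q}$ propagate when $q$ is large, and that they appear for every $q$ when $\gamma>0$. They listed three open questions.
\begin{itemize}
\item[(a)] Do Gaussian bounds propagate, and do exponential bounds appear?
\item[(b)] What happens when $\kappa\notin[0,2]$?
\item[(c)] Their main theorem concerns solutions known beforehand to decay faster than any power. Can this assumption be dropped?
\end{itemize}
We answer (a), with the optimal exponent, and we answer (c) for bounded solutions. As for (b), our estimates hold for $\kappa>2$, and they hold for $\kappa<0$ under one more hypothesis.

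\subsection{Known results of conditional regularisation}

The $L^\infty$ estimate under \eqref{e:hydro} is due to Silvestre \cite{Sil}. For $\kappa\in[0,2]$, Imbert and Silvestre obtained H\"older estimates \cite{IS1} and then $C^\infty$ estimates with arbitrary polynomial weights \cite{IS2}. A Gaussian \emph{lower} bound is proved in \cite{IMS2}. It is pointed out in \cite{IS2}, and again in \cite{LLX}, that these estimates do not propagate Gaussian decay, which some local existence theorems require. For the Landau equation, conditional Gaussian upper bounds were obtained in \cite{CSS,Sne}.

\subsection{Main results}

\begin{defn}\label{d:sol}
A \emph{solution} is a bounded continuous function $f\ge0$ on $[0,T]\times\T^d\times\R^d$ such that, for $t>0$, the derivatives $\partial_tf,\nabla_xf,\nabla_vf,D_v^2f$ are continuous and \eqref{e:boltz} holds pointwise. We write $f_0=f(0,\cdot,\cdot)$. A solution has \emph{rapid decay} on a time interval $I$ if $\vv^qf$ is bounded on $I\times\T^d\times\R^d$ for every $q$, where $\vv=(1+|v|^2)^{1/2}$.
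\end{defn}

For very soft potentials, and only for them, we add the hypothesis
\begin{equation}\label{e:soft}
f\le L_0\vv^{-q_1}\qquad\text{for some $q_1\ge0$ with }(d+1-q_1)|\kappa|<2d+\gamma .
\end{equation}
By \emph{the data} we mean $d$, the collision kernel, $m_0,M_0,E_0,H_0$, and also $q_1,L_0$ if $\kappa<0$. The time $T$ and the qualitative bounds of Definition~\ref{d:sol} are not part of the data.

\begin{thm}[Gaussian and exponential upper bounds]\label{t:main}
Let $\gamma\in(-d,2]$ and $s\in(0,1)$. Let $f$ be a solution with rapid decay on $[0,T]$ that satisfies \eqref{e:hydro}, and also \eqref{e:soft} if $\kappa<0$.
\begin{enumerate}
\item \textbf{Propagation.} Let $p\in(0,2]$ and suppose that $f_0\le Ce^{-a_0|v|^p}$ with $a_0>0$. There are $N,a>0$, depending only on the data and on $C,a_0,p$, such that
\[
f(t,x,v)\le Ne^{-a|v|^p}\qquad\text{on }[0,T]\times\T^d\times\R^d .
\]
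If $p<2$, one can take $a=a_0$.
\item \textbf{Appearance.} Let $\gamma>0$ and $\rho:=\min\{\frac{\gamma}{1-s},2\}$. There are $N,a>0$, depending only on the data, such that
\[
f(t,x,v)\le N\big(1+t^{-\frac d{2s}}\big)\exp\Big(-a\min\big\{t^{\rho/\gamma}|v|^\rho,\ |v|^2\big\}\Big)\qquad\text{on }(0,T]\times\T^d\times\R^d .
\]
\end{enumerate}
\end{thm}

\begin{thm}[Matching lower bound]\label{t:lower}
Let $\kappa\in[0,2]$ and let $f$ be a solution satisfying \eqref{e:hydro}. Suppose that $f_0\ge Ae^{-a\vv^p}$ with $A,a>0$ and $p\in(0,2]$. Then, with $K$ depending only on the data and $\gamma_+=\max(\gamma,0)$,
\[
f(t,x,v)\ge A\exp\Big(-\big[(a\vv^p)^{1-s}+Kt\vv^{\gamma_+}\big]^{\frac1{1-s}}\Big).
\]
\end{thm}

\begin{thm}[Solutions without a priori decay]\label{t:nodecay}
Let $\kappa\in[0,2]$, let $f$ be a solution satisfying \eqref{e:hydro}, and let $\mathcal E(t)=\iint f|v|^2\dd v\dd x$.
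\begin{enumerate}
\item Let $\gamma>0$. Then $f$ has rapid decay on $[\delta,T]$ for every $\delta>0$ if and only if $\mathcal E$ is non-increasing on $(0,T]$. In that case Theorem~\ref{t:main}(2) holds for $f$.
\item Suppose that $\vv^qf_0$ is bounded for every $q$. If $\gamma\le0$, or if $\mathcal E$ is non-increasing on $[0,T]$, then $f$ has rapid decay on $[0,T]$. In particular Theorem~\ref{t:main}(1) applies.
\item The condition on $\mathcal E$ in (2) cannot be dropped. If $d=3$ and $\gamma\in(0,1]$, there is a solution satisfying \eqref{e:hydro}, with $f_0$ a Maxwellian, such that $\vv^qf$ is unbounded for every $q>5$.
\end{enumerate}
\end{thm}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Let $\gamma>0$ and $\kappa<2$, and take $f_0=e^{-\vv^p}$ with $p<\rho$. Theorems~\ref{t:main} and~\ref{t:lower} give
\[
-\ln f(t,x,v)\approx(t|v|^\gamma)^{\frac1{1-s}}\qquad\text{as }|v|\to\infty,
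\]
with constants independent of $t$. So the powers of both $|v|$ and $t$ in the exponential are optimal. If $\kappa\ge2$, then $\rho=2$, which is optimal because Maxwellians are solutions. Thus, for hard potentials, Gaussian tails appear exactly when $\kappa\ge2$. If $\gamma\le0\le\kappa$, Theorem~\ref{t:lower} shows that no exponential tail appears. For inverse power laws with $\alpha>5$ one has $\rho=(\alpha-5)/(\alpha-2)$.
\item For $p=2$ one cannot always take $a=a_0$. Compactly supported initial data satisfy the hypothesis for every $a_0$, whereas a Gaussian lower bound appears \cite{IMS2}.
\item In \eqref{e:soft} the value $q_1=d$ is always allowed. For inverse power laws in dimension three, $q_1=0$ is allowed when $\alpha>23/11$. If the constants may depend on $T$, an unweighted $L^\infty$ bound always suffices (Remark~\ref{r:finiteT}).
\end{enumerate}
\end{remarks}

\subsection{Decay at large velocities: earlier work}

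\subsubsection{Moment estimates}
For the spatially homogeneous equation with cutoff, the theory of exponential moments goes back to Bobylev \cite{Bob}; see also \cite{ACGM}. The work closest to ours is that of Fournier \cite{Fou}, on the homogeneous equation without cutoff with $d=3$ and $\gamma\in(0,1]$. He proved that exponential $L^1$ moments of any order in $(0,2]$ propagate, and that a moment of order $\min\{\gamma/(1-s),2\}$ is created. The exponent $\rho$ is therefore his. Theorem~\ref{t:main} is a pointwise and spatially inhomogeneous counterpart of his result, and Theorem~\ref{t:lower} shows that the exponent is sharp. For inhomogeneous solutions close to equilibrium, exponential moments are propagated in \cite{CHJ}. The role of non-increasing energy in the homogeneous cutoff theory was identified in \cite{MW,Wen}.

\subsubsection{Pointwise decay}
In the homogeneous case, Maxwellian upper bounds with cutoff are due to Gamba, Panferov and Villani \cite{GPV}. Without cutoff, Gamba, Pavlovi\'c and Taskovi\'c \cite{GPT} deduce exponentially weighted $L^\infty$ bounds from weighted $L^1$ bounds. To our knowledge, all earlier upper bounds for inhomogeneous non-cutoff solutions that are conditional on \eqref{e:hydro} are polynomial. Cameron and Snelson \cite{CS} extended \cite{IMS} to $\kappa>2$. Henderson, Snelson and Tarfulea \cite{HST2} treated soft potentials and low decay exponents, with constants depending on $T$. Imbert and Loher \cite{IL} obtained decay up to order $d+1$ in bounded domains. Golding, Henderson and Silvestre \cite{GHS} propagate polynomial decay under a time-integrated weighted $L^\infty$ bound in place of \eqref{e:hydro}. Partial answers to question (c) are given in \cite[Section~5]{IMS}.

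\subsection{Strategy of proof}

The method is that of \cite{Sil,IMS}. We touch $f$ from above by a barrier $g$, and we split $Q(f,f)$ at the contact point into a good term, bad terms and a non-singular term. The difficulty with exponential barriers is that the bad terms contain exponential moments of $f(t,x,\cdot)$, for which no estimate is available pointwise in $x$.

We describe a radial barrier by its logarithmic slope $\Lambda=-v\cdot\nabla\ln g$ and by the length $\ell=|v|/\sqrt\Lambda$, over which $g$ varies in the directions orthogonal to $v$. Proposition~\ref{p:key} says that
\[
Q(f,f)\lesssim-|v|^\gamma\Lambda^s g
\]
as soon as a weighted energy of $f$ is small compared with $\ell^2$. We use it twice. The first use gives a polynomial bound $f\le N\vv^{-q}$. The second concerns the barrier $2N\vv^{-q}e^{-a|v|^2}$. Up to the contact time, this barrier itself bounds the weighted energy by a multiple of $N$, \emph{whatever the value of $a$}. On the other hand, the polynomial bound forces $\ell^2\gtrsim1/a$ at the contact point. So the estimate closes for small $a$. The exponent $\rho$ comes from the equation $\partial_t\Lambda=|v|^\gamma\Lambda^s$.

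\subsection{Open questions}

We do not know whether \eqref{e:soft} can be removed. This would require an $L^\infty$ estimate for very soft potentials under \eqref{e:hydro} alone, which is a well-known open problem. We have not extended Theorem~\ref{t:nodecay} to $\kappa\notin[0,2]$, and we do not claim that the power of $t$ in Theorem~\ref{t:main}(2) is optimal when $\kappa>2$.

\subsection{Organisation of the article}

Section~\ref{s:prelim} collects known tools. Section~\ref{s:est} estimates the collision operator at a contact point. Theorems~\ref{t:main}, \ref{t:lower} and~\ref{t:nodecay} are proved in Sections~\ref{s:upper}, \ref{s:lower} and~\ref{s:nodecay} respectively.

\subsection{Notation}

Unless stated otherwise, the constants $c,C>0$ and those implicit in $\lesssim$ and $\approx$ depend only on the data. A subscript $q$ allows dependence on $q$ as well. We set $\tau=\min(t,1)$.

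\section{Preliminary results}\label{s:prelim}

\subsection{Carleman representation and cancellation lemma}

Put $w=v'_*$, $u=w-v$ and $z=v'-v$. Then $z\perp u$ and $\tan(\theta/2)=|z|/|u|$. By \cite{ADVW,Sil} (see also \cite[Section~2.1]{IMS}), $Q=Q_s+Q_{ns}$ with
\begin{equation}\label{e:carl}
\begin{gathered}
Q_s(f,h)(v)=\int_{\R^d}f(w)I_w[h]\dd w,\qquad I_w[h]=\mathrm{p.v.}\int_{z\perp u}\big[h(v+z)-h(v)\big]\,k\dd z,\\
Q_{ns}(f,h)(v)=C_S\,h(v)\int_{\R^d}f(w)|v-w|^\gamma\dd w .
\end{gathered}
\end{equation}
Here $C_S\ge0$ and $k=k(|u|,|z|)\approx|u|^\kappa|z|^{-(d-1)-2s}$. The order of integration is exchanged by means of
\begin{equation}\label{e:fubini}
\int_{\R^d}\int_{z\perp u}F\dd z\dd u=\int_{\R^d}\int_{u\perp z}\frac{|u|}{|z|}\,F\dd u\dd z .
\end{equation}

The value of $Q(f,f)$ does not change if $b$ is replaced by
\[
\big[b(\cos\theta)+b(-\cos\theta)\big]\one_{\theta\le\pi/2}\approx\theta^{-(d-1)-2s}\one_{\theta\le\pi/2}.
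\]
For this symmetrised kernel, \eqref{e:carl} holds with another $C_S\ge0$ and with
\[
k\approx|u|^\kappa|z|^{-(d-1)-2s}\,\one_{|z|\le|u|}.
\]
\emph{We use the symmetrised kernel everywhere, except in Proposition~\ref{p:linf} and Theorem~\ref{t:holder}.} Since $k$ is even in $z$, the integrand of $I_w[h]$ may be replaced, on any set symmetric in $z$, by half of the second difference $h(v+z)+h(v-z)-2h(v)$. We shall often use
\begin{equation}\label{e:kint}
\int_{z\perp u}\min\big(1,|z|^2/\delta^2\big)\,k\dd z\lesssim|u|^\kappa\delta^{-2s}\qquad(\delta>0).
\end{equation}

\subsection{The cone of non-degeneracy}

Fix $R_0\ge1$ with $R_0^2\ge2E_0/m_0$, so that $\int_{B_{R_0}}f\dd v\ge m_0/2$. The function $f\one_{B_{R_0}}$ satisfies \eqref{e:hydro} with other constants, because $\int f(\ln f)_-\dd v$ is controlled by $M_0$ and $E_0$. Applying \cite[Lemma~7.1]{Sil} (restated in \cite[Lemma~2.2]{IMS}) to it gives the following.

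\begin{lemma}\label{l:cone}
Let $f=f(v)$ satisfy \eqref{e:hydro}. For each $v$ there is a cone $\Xi\subset\R^d$ such that $|\Xi\cap B_r|\ge c_1r^d/\vv$ for all $r>0$, and
\[
\int_{u\perp z}(f\one_{B_{R_0}})(v+u)\,|u|^{\kappa+1}\dd u\ge c_1\vv^{\kappa+1}\qquad\text{for all }z\in\Xi\setminus\{0\}.
\]
The constant $c_1>0$ depends only on the data.
\end{lemma}

When $\kappa<0$ we use the lemma only for $|v|\ge2R_0$. There $|u|\approx|v|$ in the integral, so the value of $\kappa$ plays no role.

\subsection{First contact points and the $L^\infty$ bound}

Let $f$ be a solution and let $g(t,v)>0$ be continuous for $t>0$. Suppose that $f<g$ for small $t>0$, and that $f/g\to0$ uniformly as $|v|\to\infty$. If $f<g$ fails somewhere, there is a \emph{first contact point} $(t,x,v)$: one has $f<g$ before time $t$, $f\le g$ at time $t$, and equality at $(t,x,v)$. At this point $\nabla_xf=0$, and therefore
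\begin{equation}\label{e:contact}
Q(f,f)=\partial_tf\ge\partial_t^-g:=\liminf_{h\downarrow0}\frac{g(t,v)-g(t-h,v)}h .
\end{equation}

\begin{prop}[\cite{Sil,IMS}]\label{p:linf}
Let $\kappa\ge0$ and let $f$ be a solution with rapid decay on $[0,T]$ satisfying \eqref{e:hydro}. There is $N_\infty$, depending only on the data, such that
\[
\|f(t)\|_\infty\le N_\infty\min\big(\tau^{-\frac d{2s}},\,1+\|f_0\|_\infty\big).
\]
\end{prop}

\begin{proof}
For $\kappa\le2$ this is \cite[Theorem~4.1]{IMS}. For $\kappa>2$ we have $\gamma>0$, and we recall the argument of \cite{Sil}. Suppose that $f(t,x,\cdot)$ attains its maximum $m$ at $v$. The set $\{f>m/2\}$ has measure at most $2M_0/m$. Choose $r$ with $c_1r^d/\vv=4M_0/m$. Then $f(v+z)\le m/2$ on at least half of $\Xi\cap B_r$. By \eqref{e:fubini} and Lemma~\ref{l:cone},
\[
Q_s(f,f)(v)\lesssim-m\vv^\kappa r^{-2s}\approx-m^{1+\frac{2s}d}\vv^{\kappa-\frac{2s}d}\le-m^{1+\frac{2s}d}\vv^\gamma .
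\]
Since $Q_{ns}(f,f)(v)\lesssim m\vv^\gamma$, we get $Q(f,f)(v)\lesssim-m^{1+2s/d}$ for large $m$. This contradicts \eqref{e:contact} for the barriers $N\tau^{-d/(2s)}$ and $N(1+\|f_0\|_\infty)$ when $N$ is large.
\end{proof}

\section{Technical estimates on the collision operator}\label{s:est}

\subsection{A class of barriers}

We call \emph{slope} a continuous function $\lambda:[0,\infty)\to[0,\infty)$ such that
\[
\lambda\text{ is non-decreasing},\qquad \lambda(\xi)/\xi^2\text{ is non-increasing},\qquad\int_0^1\lambda(\xi)\frac{\mathrm d\xi}\xi<\infty .
\]
A slope is locally Lipschitz on $(0,\infty)$. Sums and minima of slopes are slopes, and so is $\min(\lambda,n)$ for a constant $n>0$. The associated weight is
\[
W_\lambda(v)=\exp\int_0^{|v|}\lambda(\xi)\frac{\mathrm d\xi}\xi .
\]
As a function of $|v|^2$, $\ln W_\lambda$ is concave, non-decreasing, and zero at the origin. It is therefore subadditive, that is,
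\begin{equation}\label{e:W1}
W_\lambda(v)\le W_\lambda(y)W_\lambda(w)\qquad\text{if }|v|^2\le|y|^2+|w|^2 .
\end{equation}
The monotonicity of $\lambda$ gives
\begin{equation}\label{e:W2}
W_\lambda(y)\ge\big(|y|/|v|\big)^{\lambda(|v|)}\,W_\lambda(v)\qquad\text{if }|y|\ge|v|>0 .
\end{equation}

Given $A,q>0$ and a slope $\mu$, possibly zero, we consider the barrier
\begin{equation}\label{e:g}
g(y)=\frac{A\langle y\rangle^{-q}}{W_\mu(y)}=\frac A{W_\lambda(y)},\qquad\lambda(\xi)=\frac{q\xi^2}{1+\xi^2}+\mu(\xi).
\end{equation}
In the rest of this section $(t,x)$ is fixed, $f$ satisfies \eqref{e:hydro}, and $v$ is a point such that
\[
f\le g\ \text{ on }\R^d,\qquad f(v)=g(v).
\]
We write
\[
R=|v|,\qquad\Lambda=\lambda(R),\qquad\ell=R/\sqrt\Lambda,
\]
and we assume that $\Lambda\ge\max(64,d+5)$ and $\ell\ge6R_0$. In particular $\ell\le R/8$.

\begin{lemma}\label{l:hess}
Let $z\perp(w-v)$ with $0<|z|\le R/4$. For almost every $y$ on the segment $[v-z,v+z]$,
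\[
D^2g(y)z\cdot z\le\frac{\lambda(|y|)}{|y|^2}\,g(y)\,|z|^2\Big(3\ell^{-2}\min(|w|+|z|,2R)^2-1\Big),\qquad\frac{\lambda(|y|)}{|y|^2}\le2\ell^{-2}.
\]
\end{lemma}

\begin{proof}
The function $g$ is locally $C^{1,1}$ away from the origin, and $\nabla g(y)=-g(y)\lambda y/|y|^2$ with $\lambda=\lambda(|y|)$. Since $\lambda'\ge0$,
\[
D^2g(y)z\cdot z\le\frac{\lambda\, g(y)}{|y|^2}\Big((\lambda+2)\frac{(y\cdot z)^2}{|y|^2}-|z|^2\Big).
\]
We have $\frac34R\le|y|\le\frac54R$, so the slope property gives $\lambda\le\frac{25}{16}\Lambda$ and $\lambda/|y|^2\le\frac{16}9\ell^{-2}$. With $\Lambda\ge64$ we also get $(\lambda+2)/|y|^2\le3\ell^{-2}$. Finally $v\cdot z=w\cdot z$, so that $|y\cdot z|\le\min(|w|+|z|,2R)\,|z|$.
\end{proof}

We split $Q_s(f,f)(v)=\mathcal G+\mathcal B_1+\mathcal B_2$ by restricting the double integral in \eqref{e:carl} to the following regions:
\[
\mathcal G:\ |w|\le\tfrac\ell6;\qquad\quad
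\mathcal B_1:\ |w|>\tfrac\ell6,\ |v+z|\ge\tfrac R4;\qquad\quad
\mathcal B_2:\ |w|>\tfrac\ell6,\ |v+z|<\tfrac R4 .
\]
The estimates involve three non-negative quantities:
\begin{gather*}
P=R^{\kappa+1}\int_{\Xi\cap B_{R/4}}\frac{(g-f)(v+z)}{|z|^{d+2s}}\dd z,\qquad
\Xf=\int_{\R^d}f(w)W_\mu(w)\,|w|^2\Big(1+\frac{|w|}R\Big)^{(\kappa-2)_+}\dd w,\\
\Xn=\one_{\gamma<0}\,R^{2-\gamma}\int_{|w-v|\le R/2}f(w)W_\mu(w)\,|v-w|^\gamma\dd w .
\end{gather*}

\subsection{The good term}

\begin{lemma}\label{l:good}
$\mathcal G\lesssim-R^\gamma\Lambda^sg(v)-P$.
\end{lemma}

\begin{proof}
Let $|w|\le\ell/6$. Then $|u|\approx R$ and $|u|\ge R/4\ge2\ell$. For $|z|\le\ell/3$, Lemma~\ref{l:hess} shows that the second difference of $g$ is non-positive. For $|z|\ge\ell/3\ge2|w|$,
\[
|v\pm z|^2=R^2\pm2w\cdot z+|z|^2\ge R^2+|z|(|z|-2|w|)\ge R^2,
\]
so $g(v\pm z)\le g(v)$. If $\ell\le|z|\le2\ell$, the same computation gives $|v\pm z|^2\ge R^2(1+\frac1{2\Lambda})$. By \eqref{e:W2},
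\[
g(v\pm z)\le\Big(1+\frac1{2\Lambda}\Big)^{-\Lambda/2}g(v)\le e^{-1/6}g(v).
\]
Hence $I_w[g]\lesssim-R^\kappa\ell^{-2s}g(v)=-R^\gamma\Lambda^sg(v)$.

Now $I_w[f]=I_w[g]-\int_{z\perp u}(g-f)(v+z)\,k\dd z$, and the last integrand is non-negative. We multiply by $f(w)$ and integrate over $B_{\ell/6}\supset B_{R_0}$. For the first term we use $\int_{B_{R_0}}f\ge m_0/2$. In the second we keep only $|w|\le R_0$ and $|z|\le R/4$, and we apply \eqref{e:fubini} and Lemma~\ref{l:cone}.
\end{proof}

\subsection{The bad terms}

\begin{lemma}\label{l:B1}
$\mathcal B_1\lesssim4^q\,R^\gamma\Lambda^sg(v)\;\ell^{-2}(\Xf+\Xn)$.
\end{lemma}

\begin{proof}
Let $|w|>\ell/6$. Every point $y=v+z$ with $z\perp u$ satisfies $|y|^2=R^2+2w\cdot z+|z|^2\ge R^2-|w|^2$. By \eqref{e:W1},
\begin{equation}\label{e:ratio}
g(y)\le4^q\,W_\mu(w)\,g(v)\qquad\text{if moreover }|y|\ge R/4 .
\end{equation}
Put $\Theta=\min(|w|,R)^2/\ell^2$, so that $\Theta\ge1/36$. For $|z|\le\ell$ we use $f\le g$, Lemma~\ref{l:hess} and \eqref{e:ratio} to get
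\[
f(v+z)+f(v-z)-2f(v)\lesssim4^qW_\mu(w)g(v)\,\Theta\,|z|^2/\ell^2 .
\]
For $|z|>\ell$ and $|v+z|\ge R/4$, we bound $f(v+z)-f(v)$ by the right-hand side of \eqref{e:ratio}. Then \eqref{e:kint} yields
\[
\mathcal B_1\lesssim4^qR^\gamma\Lambda^sg(v)\,\ell^{-2}\int f(w)W_\mu(w)\,\min(|w|,R)^2\Big(\frac{|v-w|}R\Big)^\kappa\dd w .
\]
If $\kappa\ge0$ or $|v-w|\ge R/2$, the factor multiplying $fW_\mu$ is $\lesssim|w|^2(1+|w|/R)^{(\kappa-2)_+}$. Otherwise $\gamma<\kappa<0$ and $|v-w|<R/2$, and this factor is at most $R^2(|v-w|/R)^\gamma$.
\end{proof}

\begin{lemma}\label{l:B2}
$\mathcal B_2\lesssim R^\gamma g(v)$.
\end{lemma}

\begin{proof}
Let $v'=v+z$ with $|v'|<R/4$, so that $|z|\approx R$. On the support of $k$ we have $|u|\ge|z|\ge\frac34R\ge3|v'|$. Since $u\cdot v=u\cdot v'$, it follows that $|v+u|^2\ge R^2+|u|^2/3$. We discard $-f(v)$, apply \eqref{e:fubini}, and bound $f(v+u)$ by $g(v+u)$ and then by \eqref{e:W2}:
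\[
\mathcal B_2\lesssim g(v)\,R^{-d-2s}\int_{|v'|<R/4}f(v')\int_{u\perp z,\ |u|\ge3R/4}|u|^{\kappa+1}\Big(1+\frac{|u|^2}{3R^2}\Big)^{-\Lambda/2}\dd u\dd v' .
\]
The inner integral is $\lesssim R^{\kappa+d}$, because $\Lambda\ge d+5>d+\kappa+1$.
\end{proof}

\subsection{The non-singular term and the main estimate}

Since $\gamma\le2$ and $W_\mu\ge1$, the bounds on mass and energy give
\[
Q_{ns}(f,f)(v)\lesssim R^\gamma g(v)\big(1+R^{-2}\Xn\big).
\]
We add this to Lemmas~\ref{l:good}, \ref{l:B1} and~\ref{l:B2}. For large $\Lambda$, the good term absorbs the terms of size $R^\gamma g(v)$. We obtain the following estimate.

\begin{prop}\label{p:key}
There are $\Lambda_0,c_0,C_0>0$, depending only on the data, such that if $\Lambda\ge\Lambda_0$ and $\ell\ge6R_0$, then
\[
Q(f,f)(v)\le R^\gamma\Lambda^sg(v)\Big(-c_0+C_04^q\,\ell^{-2}(\Xf+\Xn)\Big)-c_0P .
\]
\end{prop}

From now on we take
\[
q\ge q_0:=\max\{2\Lambda_0,\ d+2+d/s\}.
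\]
Then $q>d+4$, and $\Lambda\ge q/2\ge\Lambda_0$ whenever $R\ge1$.

\subsection{Polynomial barriers}

The lower bound on $P$ in the next proof is the argument of \cite{Sil,IMS}.

\begin{prop}\label{p:poly}
Let $\mu=0$ and $Y=R^{d+1}g(v)$. If $\kappa<0$, assume \eqref{e:soft}. There are $R_q\ge1$ and $c_q>0$, independent of $A$, such that
\[
Q(f,f)(v)\le-c_qR^\gamma\big(1+Y^{\frac{2s}d}\big)g(v)\qquad\text{if }R\ge R_q .
\]
\end{prop}

\begin{proof}
Here $q/2\le\Lambda\le q$ and $\ell\approx_qR$, so Proposition~\ref{p:key} applies for large $R$.

\emph{The negative terms.} On $B_{R/4}(v)$ we have $g\ge2h$, where $h=\frac12(\frac45)^qg(v)$. The subset of this ball where $f>h$ has measure at most $2E_0/(hR^2)$. Choose $r$ with $c_1r^d/\vv=4E_0/(hR^2)$, so that $(R/r)^d\approx_qY$. If $Y$ exceeds a constant $Y_q$, then $r\le R/4$, and $(g-f)(v+z)\ge h$ on at least half of $\Xi\cap B_r$. In that case
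\[
P\gtrsim hR^\kappa r^{-2s}\approx_qR^\gamma Y^{\frac{2s}d}g(v).
\]
Hence, whatever the value of $Y$,
\[
R^\gamma\Lambda^sg(v)+P\gtrsim_qR^\gamma\big(1+Y^{\frac{2s}d}\big)g(v).
\]
It now suffices to find $\delta>0$ such that
\begin{equation}\label{e:Xsmall}
R^{-2}(\Xf+\Xn)\lesssim_qR^{-\delta}\big(1+Y^{\frac{2s}d}\big).
\end{equation}

\emph{The term $\Xf$.} If $\kappa\le2$, then $\Xf\le E_0$. If $\kappa>2$, let $K=(1+RY)^{1/(q-d-2)}$. We use the energy bound for $|w|\le KR$, and $f(w)\lesssim_qg(v)(|w|/R)^{-q}$ for $|w|>KR$. Since $\kappa<4$ and $q-d-2\ge d/s$,
\[
\Xf\lesssim_qK^{\kappa-2}+RYK^{d+\kappa-q}\le2K^{\kappa-2}\le2(1+RY)^{\frac{2s}d}\lesssim R\big(1+Y^{\frac{2s}d}\big).
\]

\emph{The term $\Xn$.} Let $\gamma<0$. On $B_{R/2}(v)$ we have $f\lesssim_qg(v)$, and the mass of this ball is at most $4E_0/R^2$. Splitting the integral at $|v-w|=(R^2g(v))^{-1/d}$ gives
\[
R^{-2}\Xn\lesssim_qR^{|\gamma|-2}\big(R^2g(v)\big)^{\frac{|\gamma|}d}=R^{-2+\frac{|\gamma|}d}\,Y^{\frac{|\gamma|}d}.
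\]
If $\kappa\ge0$, then $|\gamma|\le2s<d$, and this is at most $R^{-1}(1+Y^{2s/d})$. If $\kappa<0$, then $|\gamma|=2s+|\kappa|$ and $Y=R^{d+1}f(v)\le L_0R^{d+1-q_1}$. We get the bound $R^{-\delta}Y^{2s/d}$ with
\[
\delta=\frac{2d+\gamma-(d+1-q_1)|\kappa|}d,
\]
which is positive by \eqref{e:soft}. This proves \eqref{e:Xsmall}.
\end{proof}

\subsection{Exponential barriers}

The parameter $V$ below is the speed above which a polynomial bound is available. It will be $1$ for propagation and $\tau^{-1/\gamma}$ for appearance.

\begin{prop}\label{p:exp}
Given $N>0$ and $q\ge q_0$, there is $\eps_0\in(0,1]$, depending only on $N$, $q$ and the data, with the following property. Let $V\ge1$ and $0<\eps\le\eps_0$, and suppose that
\[
f\le NV^{q-d-1}\langle\cdot\rangle^{-q},\qquad A=2NV^{q-d-1},\qquad\mu(\xi)\le\eps\,\xi^2/V^2\ \text{ for all }\xi .
\]
Then any point $v$ at which $g$ touches $f$ from above satisfies
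\[
R\ge V/\sqrt\eps\qquad\text{and}\qquad Q(f,f)(v)\le-\frac{c_0}2R^\gamma\Lambda^sg(v).
\]
\end{prop}

\begin{proof}
The equality $f(v)=g(v)$ and the polynomial bound force $W_\mu(v)\ge2$. Since $\ln W_\mu(v)\le\eps R^2/(2V^2)$, we get $R^2\ge V^2/\eps$. Consequently
\[
\ell^{-2}\le\frac{q+\mu(R)}{R^2}\le\frac{(q+1)\,\eps}{V^2},
\]
and Proposition~\ref{p:key} applies if $\eps_0$ is small.

For $|w|\le V$ we have $W_\mu(w)\le e^{1/2}$ and we use the energy bound. For $|w|>V$ we use $f\le g$, which gives $fW_\mu\le A|w|^{-q}$. As $R\ge V$ and $q>d+4$,
\[
\Xf\lesssim_q1+AV^{d+2-q}=1+2NV,\qquad\Xn\lesssim_qAR^{d+2-q}\le2NV .
\]
Thus $\ell^{-2}(\Xf+\Xn)\lesssim_q(1+N)\eps$, and the conclusion follows for small $\eps_0$.
\end{proof}

\section{Maximum principle and proof of the upper bounds}\label{s:upper}

In this section $f$ is as in Theorem~\ref{t:main}.

\subsection{Polynomial bounds}

For $\kappa\ge0$, bounds of the following type are known \cite{IMS,CS}. We need a sharper dependence on time than the one in \cite{IMS}.

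\begin{prop}\label{p:polybounds}
Let $q\ge q_0$.
\begin{enumerate}
\item If $f_0\le C\vv^{-q}$, then $f\le N\vv^{-q}$, where $N\ge C$ depends only on $C$, $q$ and the data.
\item If $\gamma>0$, then $f\le N\tau^{-\beta}\vv^{-q}$, where $\beta=(q-d-1)/\gamma$ and $N$ depends only on $q$ and the data.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $g=N\vv^{-q}$ with $N>C$. By Proposition~\ref{p:linf} or by \eqref{e:soft}, $f\le L$ with $L$ depending only on $C$ and the data. A first contact point satisfies $\vv^q\ge N/L$, hence $R\ge R_q$ if $N$ is large. Then $Q(f,f)<0$ by Proposition~\ref{p:poly}, which contradicts \eqref{e:contact}.

(2) Let $g=N\tau^{-\beta}\vv^{-q}$. Our choice of $q_0$ gives $\beta\ge d/(2s)$. By Proposition~\ref{p:linf}, a first contact point satisfies $\vv^q\ge N/N_\infty$, so again $R\ge R_q$ for large $N$. As in (1), the case $t>1$ is impossible. If $t\le1$, put $y=tR^\gamma$. Then \eqref{e:contact} and Proposition~\ref{p:poly} give
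\[
c_q\,y\big(1+Y^{\frac{2s}d}\big)\le\beta,\qquad\text{while}\qquad Y\ge2^{-q/2}Ny^{-\beta}.
\]
In particular $y\le\beta/c_q$. Since $1-2s\beta/d\le0$, we find
\[
1\gtrsim_qyY^{\frac{2s}d}\gtrsim_qN^{\frac{2s}d}\,y^{1-\frac{2s\beta}d}\gtrsim_qN^{\frac{2s}d}.
\]
This is false for large $N$.
\end{proof}

\begin{remark}\label{r:finiteT}
Let $\kappa<0$, and assume only $f\le L$ in place of \eqref{e:soft}. For $\mu=0$ we have $R^{\gamma-2}(\Xf+\Xn)\lesssim1+L$. So Proposition~\ref{p:key} gives $Q(f,f)\le C_q(1+L)g$ at contact points with $R$ large. If $f_0\lesssim\vv^{-q}$, the barrier $Ne^{Kt}\vv^{-q}$ with $N,K$ large then yields \eqref{e:soft}, with $L_0$ depending on $T$. Compare \cite{HST2}.
\end{remark}

\subsection{Propagation of exponential and Gaussian bounds}

We first prove a statement for general weights.

\begin{prop}\label{p:general}
Let $q\ge q_0$, let $\mu_0$ be a slope, and suppose that $f_0\le C\vv^{-q}/W_{\mu_0}$. There are $N,\eps>0$, depending only on $C$, $q$ and the data, such that
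\[
f\le2N\vv^{-q}/W_\mu\qquad\text{with }\mu(\xi)=\min\{\mu_0(\xi),\eps\xi^2\}.
\]
\end{prop}

\begin{proof}
Take $N$ from Proposition~\ref{p:polybounds}(1) and $\eps=\eps_0$ from Proposition~\ref{p:exp}. For $n\ge1$ let $\mu_n=\min(\mu,n)$ and $g=2N\vv^{-q}/W_{\mu_n}$. Then $f_0\le g/2$. Also $W_{\mu_n}\le2\vv^n$, so $f/g\to0$ uniformly as $|v|\to\infty$. At a first contact point, Proposition~\ref{p:exp} with $V=1$ gives $Q(f,f)<0$, which contradicts \eqref{e:contact}. Hence $f<g$, and we let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
Take $q=q_0$. If $p=2$, let $\mu_0(\xi)=a_0\xi^2$, so that $W_{\mu_0}=e^{a_0|v|^2/2}$. Proposition~\ref{p:general} applies and gives the result with $a=\frac12\min(a_0,\eps)$.

If $p<2$, let $\nu(\xi)=a_0p\,\xi^p-q$. Choose $\xi_1$ so large that $\nu$ is positive and $\nu/\xi^2$ is non-increasing on $[\xi_1,\infty)$. Define the slope $\mu_0$ by $\mu_0=\nu$ on $[\xi_1,\infty)$ and $\mu_0(\xi)=\nu(\xi_1)\xi^2/\xi_1^2$ on $[0,\xi_1]$. Then $\vv^qW_{\mu_0}$ is comparable to $e^{a_0|v|^p}$, so Proposition~\ref{p:general} applies. Since $p<2$, we have $\mu=\mu_0$ outside a bounded interval. Hence $W_\mu$ is comparable to $W_{\mu_0}$, with constants depending only on $a_0,p,q,\eps$. This gives the result with $a=a_0$.
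\end{proof}

\subsection{Appearance of exponential bounds}

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
Take $q=q_0$, let $N,\beta$ be as in Proposition~\ref{p:polybounds}(2), and put $V=\tau^{-1/\gamma}$. Then $\tau^{-\beta}=V^{q-d-1}$. For $\eps\le\eps_0$ and $n\ge1$ define
\[
\mu(t,\xi)=\eps\min\big\{(t^{1/\gamma}\xi)^\rho,\ (\tau^{1/\gamma}\xi)^2\big\},\qquad\mu_n=\min(\mu,n),\qquad g=\frac{2N\tau^{-\beta}\vv^{-q}}{W_{\mu_n(t,\cdot)}(v)} .
\]
As $0<\rho\le2$, the function $\mu_n(t,\cdot)$ is a slope, and it is at most $\eps\xi^2/V^2$. Since $W_{\mu_n}\le2\vv^n$ and $f$ has rapid decay, $f/g\to0$ uniformly as $t\to0$ and as $|v|\to\infty$.

Suppose that there is a first contact point. We have $t\partial_t\mu\le\frac2\gamma\mu$, and $\mu/\xi^\rho$ is non-decreasing in $\xi$. Therefore
\[
-t\,\frac{\partial_t^-g}g\le\beta+\frac2\gamma\int_0^R\mu\,\one_{\mu\le n}\frac{\mathrm d\xi}\xi\le\beta+\frac2{\gamma\rho}\,\mu_n(t,R).
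\]
Put $y=tR^\gamma$. By \eqref{e:contact} and Proposition~\ref{p:exp},
\begin{equation}\label{e:last}
\frac{c_0}2\,y\Lambda^s\le\beta+\frac2{\gamma\rho}\,\mu_n(t,R),\qquad y\ge\tau\big(V/\sqrt\eps\big)^\gamma=\eps^{-\gamma/2}\ge1 .
\end{equation}
On the one hand $\mu_n(t,R)\le\Lambda$. On the other hand $\mu_n(t,R)\le\eps y^{\rho/\gamma}\le\eps y^{1/(1-s)}$. Hence $\mu_n(t,R)\le\eps^{1-s}y\Lambda^s$. Also $\beta\le\beta\eps^{\gamma/2}y\Lambda^s$. So \eqref{e:last} is false if $\eps$ is small, depending only on the data. We conclude that $f<g$.

We let $n\to\infty$. The slope property gives $\ln W_\mu(v)\ge\frac12\mu(t,|v|)$, and so
\[
f\le2N\vv^{-d-1}\big(\tau\vv^\gamma\big)^{-\beta}e^{-\mu(t,|v|)/2}.
\]
We use this bound when $\tau|v|^\gamma\ge1$. When $\tau|v|^\gamma<1$ we have $\mu\le1$, and we use Proposition~\ref{p:linf}. In both cases $f\lesssim\tau^{-d/(2s)}e^{-\mu(t,|v|)/2}$. For $t\ge1$ this is the claim. For $t<1$ it implies the claim, because $\min(\xi^\rho,\xi^2)\ge\xi^\rho-1$ for all $\xi\ge0$.
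\end{proof}

\section{Optimality: proof of the lower bound}\label{s:lower}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Let
\[
\psi(t,r)=\big[(ar^{p/2})^{1-s}+Ktr^{\gamma_+/2}\big]^{\frac1{1-s}},\qquad h(t,v)=Ae^{-\psi(t,\vv^2)}.
\]
The map $(\xi,\eta)\mapsto(\xi^{1-s}+\eta^{1-s})^{1/(1-s)}$ is concave and non-decreasing on $[0,\infty)^2$. The function $r^{p/2}$ is concave, and so is $r^{\gamma_+/(2-2s)}$ because $\kappa\le2$. Thus $\psi\ge0$ is concave and non-decreasing in $r\ge0$, and in particular $r\partial_r\psi\le\psi$.

Put $r=\vv^2$. The average of $\langle v+z\rangle^2$ and $\langle v-z\rangle^2$ is $r+|z|^2$. By the inequality of arithmetic and geometric means and by concavity,
\[
h(v+z)+h(v-z)\ge2Ae^{-\psi(t,r+|z|^2)}\ge2h(v)\,e^{-\psi|z|^2/r},
\]
where $\psi=\psi(t,r)$. Hence \eqref{e:kint} gives $I_w[h]\gtrsim-h(v)|v-w|^\kappa(\psi/r)^s$. Since $\kappa\in[0,2]$, we have $\int f(w)|v-w|^\kappa\dd w\lesssim\vv^\kappa$. Therefore, if $K$ is large,
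\[
Q_s(f,h)\ge-C\vv^\gamma\psi^sh\ge-\frac K{1-s}\vv^{\gamma_+}\psi^sh=\partial_th .
\]

For $\eta>0$, the function $f-h+\eta(1+t)$ is positive at $t=0$ and for large $|v|$. Suppose that it has a first zero. There $\nabla_xf=0$ and $Q(f,f)\ge Q_s(f,f)\ge Q_s(f,h)$, so that
\[
0\ge\partial_tf-\partial_th+\eta\ge\eta .
\]
This is absurd. Letting $\eta\to0$ gives $f\ge h$.
\end{proof}

\section{Removing the qualitative rapid decay assumption}\label{s:nodecay}

In this section $\kappa\in[0,2]$, so that $|\gamma|<2$, and $f$ is a solution satisfying \eqref{e:hydro}. Only qualitative information is needed, so constants may now depend on $\|f\|_\infty$ and $T$. We first show that the moments of $f$ in $L^1_{x,v}$ are finite, and then convert them into pointwise decay.

\subsection{Weak formulation}

Write $U=|v-v_*|$ and
\[
\mathcal A\chi(v,v_*)=\int_{\mathbb S^{d-1}}\big[\chi(v')+\chi(v'_*)-\chi(v)-\chi(v_*)\big]\,b\dd\sigma,
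\]
where the integration is first performed at fixed $\theta$. At fixed $\theta$, the mean of $v'-v=v_*-v'_*$ is $-\sin^2(\theta/2)(v-v_*)$. By Taylor's formula, the mean of the bracket is $\lesssim\min(\|\chi\|_\infty,\|D^2\chi\|_\infty\theta^2U^2)$. Hence
\begin{equation}\label{e:A}
|\mathcal A\chi|\lesssim\min\Big(\|\chi\|_\infty^{1-s}\|D^2\chi\|_\infty^s\,U^{2s},\ \|D^2\chi\|_\infty U^2\Big).
\end{equation}
For $\chi\in C^2_c(\R^d)$ and $0\le t_1<t_2\le T$,
\begin{equation}\label{e:weak}
\Big[\iint f\chi\dd v\dd x\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\int_{\T^d}\iint_{|v_*|\le|v|}f(v)f(v_*)\,U^\gamma\mathcal A\chi\dd v\dd v_*\dd x\dd t .
\end{equation}
Indeed, the usual weak form of $Q(f,f)$ holds when $b$ is restricted to $\theta\ge\eta$. We let $\eta\to0$ by dominated convergence, using \eqref{e:carl} and \eqref{e:kint} on one side, and \eqref{e:A} with $U^\kappa\lesssim\vv^2\langle v_*\rangle^2$ on the other. The case $t_1=0$ follows by continuity.

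Let $\phi\in C_c^2(\R^d;[0,1])$ be equal to $1$ on $B_1$. Taking $\chi=\phi(v/R)$ with $R\to\infty$ shows that the total mass is conserved. For $\chi=|v|^2\phi(v/R)$ we have $U^\gamma|\mathcal A\chi|\lesssim U^{\gamma+2}$, and $\mathcal A\chi=0$ when $|v|^2+|v_*|^2\le R^2$. By dominated convergence,
\begin{equation}\label{e:cons}
\mathcal E\text{ is constant on }[t_1,t_2]\text{ if $\gamma\le0$, or if $f$ has rapid decay on }[t_1,t_2].
\end{equation}

\subsection{Integral moments}

Let $e_R(t)=\iint_{|v|\ge R}f|v|^2\dd v\dd x$. The next lemma is a truncated Povzner inequality, in the spirit of \cite{MW}.

\begin{lemma}\label{l:povzner}
If $\mathcal E(t_2)\le\mathcal E(t_1)$ with $t_1<t_2$, and $R\ge R_0$, then
\begin{equation}\label{e:povzner}
e_{2R}(t_2)+R^\gamma\int_{t_1}^{t_2}(e_{3R}-e_{6R})\dd t\lesssim e_R(t_1)+R^{\gamma-2}\int_{t_1}^{t_2}e_{R/2}\dd t .
\end{equation}
\end{lemma}

\begin{proof}
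Fix a convex $C^2$ function $\zeta$ with $\zeta(r)=0$ for $r\le1$ and $\zeta(r)=r-\frac32$ for $r\ge2$. Put $\Phi(r)=R^2\zeta(r/R^2)$ and $\chi(v)=\Phi(|v|^2)$. Then $\chi=|v|^2-\frac32R^2+\tilde\chi$, where $\tilde\chi\in C^2_c$, $\|\tilde\chi\|_\infty\lesssim R^2$ and $\|D^2\tilde\chi\|_\infty\lesssim1$. Moreover $\mathcal A\chi=\mathcal A\tilde\chi$. The mass is conserved and $\mathcal E(t_2)\le\mathcal E(t_1)$, so \eqref{e:weak} holds for $\chi$ with $\le$ in place of equality. Also $e_{2R}\lesssim\iint f\chi\le e_R$. In view of \eqref{e:hydro} and $\int_{B_R}f\ge m_0/2$, it suffices to prove that, for $|v_*|\le|v|$,
\begin{equation}\label{e:pov2}
U^\gamma\mathcal A\chi\le CR^{\gamma-2}|v|^2|v_*|^2\,\one_{|v|\ge R/2}-cR^{\gamma+2}\,\one_{3R\le|v|\le6R}\,\one_{|v_*|\le R}.
\end{equation}

If $|v|<R/2$, all four velocities lie in $B_R$ and $\mathcal A\chi=0$. If $|v_*|>R$, then \eqref{e:A} gives
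\[
U^\gamma|\mathcal A\chi|\lesssim R^{2-2s}|v|^\kappa\le R^\gamma|v|^2\le R^{\gamma-2}|v|^2|v_*|^2 .
\]

It remains to treat $|v|\ge R/2$ and $|v_*|\le R$. Write $\sigma=\cos\theta\,(v-v_*)/U+\sin\theta\,\omega$ with $\omega\perp(v-v_*)$. Then $|v'|^2=r+Z$ and $|v_*'|^2=r_*-Z$, where
\[
r=\cos^2\tfrac\theta2\,|v|^2+\sin^2\tfrac\theta2\,|v_*|^2,\qquad r_*=|v|^2+|v_*|^2-r,\qquad Z=U\sin\theta\;v_*\cdot\omega .
\]
After averaging over $\pm\omega$, the bracket in $\mathcal A\chi$ equals $J_1+J_2$, with
\[
J_1=\Phi(r)+\Phi(r_*)-\Phi(|v|^2)-\Phi(|v_*|^2),\qquad0\le J_2\lesssim Z^2/R^2 .
\]
Here $J_2$ is half the sum of the second differences of $\Phi$ at $r$ and $r_*$ with step $Z$.

Suppose that $U\sin(\theta/2)\ge3R$. Since $\theta\le\pi/2$, both $|v'_*-v_*|=U\sin(\theta/2)$ and $|v'-v_*|=U\cos(\theta/2)$ are at least $3R$. Thus $|v'|,|v'_*|\ge2R$ for both signs of $\omega$, and $J_2=0$. Therefore
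\[
U^\gamma\!\int J_2\,b\dd\sigma\lesssim\frac{U^{\gamma+2}|v_*|^2}{R^2}\int_0^{CR/U}\theta^{1-2s}\dd\theta\lesssim R^{-2s}U^\kappa|v_*|^2\lesssim R^{\gamma-2}|v|^2|v_*|^2 .
\]
By convexity, $J_1\le0$. If $3R\le|v|\le6R$ and $\theta\in[\pi/3,\pi/2]$, then $r,r_*\ge2R^2$, and so $J_1=|v_*|^2-\frac32R^2\le-R^2/2$. As $U\approx R$ in this case, \eqref{e:pov2} follows.
\end{proof}

\begin{lemma}\label{l:moments}\leavevmode
\begin{enumerate}
\item If $\gamma>0$ and $\mathcal E$ is non-increasing on $(0,T]$, then $\sup_{[\delta,T]}e_R=O(R^{-j})$ for all $j$ and all $\delta>0$.
\item Under the hypotheses of Theorem~\ref{t:nodecay}(2), $\sup_{[0,T]}e_R=O(R^{-j})$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the bound holds for $j=0$, and we improve $j$ by a fixed amount at each step.

(2) By hypothesis or by \eqref{e:cons}, $\mathcal E$ is non-increasing on $[0,T]$. Inequality \eqref{e:povzner} with $t_1=0$ improves $j$ to $j+2-\gamma$.

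(1) Suppose that $\sup_{[t_1,T]}e_R=O(R^{-j})$ with $t_1>0$. By \eqref{e:povzner} and summation over dyadic shells, $\int_{t_1}^Te_R\dd t=O(R^{-j-\gamma})$. Hence $\sum_n2^{n(j+\gamma/2)}e_{2^n}(t)$ is finite for almost every $t\in(t_1,T)$. We apply \eqref{e:povzner} from such a time $t_1'$, which may be taken arbitrarily close to $t_1$. This gives the exponent $j+\min(\gamma/2,2-\gamma)$ on $[t_1',T]$.
\end{proof}

\subsection{Two continuity estimates}

Fix $(t_0,x_0,v_0)$ with $R=|v_0|\ge2$. Let $T_0$ be the linear map that sends $v_0$ to $v_0/R$ and fixes $v_0^\perp$ pointwise. Define
\[
\bar f(t,x,v)=f\big(t_0+R^{-\kappa}t,\ x_0+R^{-\kappa}(T_0x+tv_0),\ v_0+T_0v\big),\qquad\mathcal Q_r=(-r^{2s},0]\times B_{r^{1+2s}}\times B_r .
\]

\begin{thm}[Imbert and Silvestre \cite{IS1,IS2}]\label{t:holder}
There are $\alpha_0,C>0$, depending only on the data and $\|f\|_\infty$, with the following property. If $0<r\le1$, $r^{2s}\le t_0$ and $\delta\le r/2$, then
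\[
|\bar f-\bar f(0,0,0)|\le C(\delta/r)^{\alpha_0}\qquad\text{in }\mathcal Q_\delta .
\]
\end{thm}

This is the local H\"older estimate for bounded solutions \cite[Theorem~1.5]{IS1}, combined with the change of variables of \cite[Section~5]{IS2}. The latter shows that the kernel in the equation for $\bar f$ satisfies the hypotheses of the former uniformly in $v_0$. It requires \eqref{e:hydro} and, if $\gamma<0$, a bound on $f*|\cdot|^\gamma$, which holds here because $f$ is bounded. The source term $R^{-\kappa}Q_{ns}(f,f)$ is bounded as well. The article \cite{IS2} works with smooth, rapidly decaying functions. However, this part of it concerns the kernel at fixed $(t,x)$, with constants independent of smoothness and decay, and it extends to our $f$ by approximation in $v$. See also the formulation in \cite[Section~3]{HST1}.

Near the initial time we use an elementary estimate instead.

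\begin{lemma}\label{l:layer}
Let $v_0\in\R^d$ and $\delta\in(0,1]$. Let $f^-$ and $f^+$ be the infimum and the supremum of $f_0$ on $\T^d\times B_\delta(v_0)$. Then, with $C$ depending only on the data and $\|f\|_\infty$,
\[
f^--C\delta^{-2s}\langle v_0\rangle^2\,t\le f(t,x,v_0)\le f^++C\delta^{-2s}\langle v_0\rangle^2\,t .
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi(0)=0$, and $\chi=1$ outside $B_1$. For $\eta>0$ let
\[
h_\pm=f^\pm\pm\Big(\|f\|_\infty\,\chi\big(\tfrac{v-v_0}\delta\big)+Kt+\eta\Big).
\]
We have $h_-<f<h_+$ at $t=0$, and also at all times for $v\notin B_\delta(v_0)$. On $B_\delta(v_0)$, estimate \eqref{e:kint} and the boundedness of $f$ give
\[
|Q_s(f,h_\pm)|+Q_{ns}(f,f)\le C_1\delta^{-2s}\langle v_0\rangle^2 .
\]
At a first contact with $h_+$ we would have $K\le Q_s(f,h_+)+Q_{ns}(f,f)$. At a first contact with $h_-$ we would have $-K\ge Q_s(f,h_-)$. Both are impossible if $K=2C_1\delta^{-2s}\langle v_0\rangle^2$. We let $\eta\to0$.
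\end{proof}

\subsection{Proof of Theorem~\ref{t:nodecay}}

\subsubsection{From moments to pointwise decay}
Suppose that $\sup_{[0,T]}e_R=O(R^{-j})$ for all $j$. We claim that, for every $m\ge1$,
\begin{equation}\label{e:pointwise}
f(t_0,x_0,v_0)\le C_mR^{-\alpha_0m}\qquad\text{if }R=|v_0|\ge2\text{ and }t_0\ge R^{-m}.
\end{equation}
We apply Theorem~\ref{t:holder} with $r=R^{-m/(2s)}$ and $\delta=rR^{-m}$. It shows that $f(t_0,x_0,v_0)$ exceeds the mean of $\bar f$ on $\mathcal Q_\delta$ by at most $CR^{-\alpha_0m}$. The image of $\mathcal Q_\delta$ under the change of variables lies in $\{|v|\ge R/2\}$, and its time sections cover the torus a bounded number of times. The Jacobian and the volume of $\mathcal Q_\delta$ are constant multiples of powers of $R$ depending only on $m,d,\gamma,s$. So the mean of $\bar f$ is at most $CR^{j_m}\sup_te_{R/2}$ for some exponent $j_m$, and this is $O(R^{-\alpha_0m})$. This proves \eqref{e:pointwise}.

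\subsubsection{Proof of part (1)}
Rapid decay implies that $\mathcal E$ is constant, by \eqref{e:cons}. Conversely, let $\mathcal E$ be non-increasing on $(0,T]$. By Lemma~\ref{l:moments}(1), estimate \eqref{e:pointwise} applies to $f(\cdot+\delta/2)$. It gives rapid decay of $f$ on $[\delta,T]$. We then apply Theorem~\ref{t:main}(2) on $[\delta,T]$, with constants independent of $\delta$, and let $\delta\to0$.

\subsubsection{Proof of part (2)}
By Lemma~\ref{l:moments}(2), estimate \eqref{e:pointwise} holds. For $t_0\le R^{-m}$, Lemma~\ref{l:layer} with $\delta=1$ and the decay of $f_0$ give $f(t_0,x_0,v_0)\le C_mR^{2-m}$. As $m$ is arbitrary, $f$ has rapid decay on $[0,T]$.

\subsubsection{Proof of part (3)}
We adapt the construction of Wennberg \cite{Wen}, in which energy enters from infinite velocities. Let $\mathcal M$ be a Maxwellian, and let $h\ge0$ be a non-zero smooth function supported in $\{1\le|v|\le2\}$. Set
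\[
f_0^n(v)=\mathcal M(v)+n^{-5}h(v/n).
\]
For $d=3$ and $\gamma\in(0,1]$, every non-negative, non-zero Schwartz initial datum gives rise to a global smooth solution of the homogeneous equation that remains in the Schwartz class \cite{He}. Let $f^n$ be this solution. It conserves mass and energy, and its entropy does not increase. Hence the $f^n$ satisfy \eqref{e:hydro} uniformly, and their energy is $\int(\mathcal M+h)|v|^2\dd v$. They are uniformly bounded, by Proposition~\ref{p:linf}. By \cite[Theorem~1.2]{IS2}, every derivative of $f^n$, multiplied by any power of $\vv$, is bounded on $[\delta,T]\times\R^3$ uniformly in $n$, for each $\delta>0$.

A subsequence therefore converges for $t>0$ to a smooth bounded solution $f$ that satisfies \eqref{e:hydro} and has energy $\int(\mathcal M+h)|v|^2\dd v$. Lemma~\ref{l:layer} holds uniformly in $n$, and $f_0^n\to\mathcal M$ uniformly. So $f$ extends continuously to $t=0$ with $f_0=\mathcal M$, and it is a solution in the sense of Definition~\ref{d:sol}. (We do not claim that it is differentiable at $t=0$.) If $\vv^qf$ were bounded for some $q>5$, the energy would be continuous at $t=0$ by dominated convergence. But it jumps by $\int h|v|^2\dd v>0$. \qed

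\begin{thebibliography}{99}

\bibitem{ADVW} R.~Alexandre, L.~Desvillettes, C.~Villani and B.~Wennberg, Entropy dissipation and long-range interactions, \emph{Arch. Ration. Mech. Anal.} 152 (2000).

\bibitem{ACGM} R.~Alonso, J.~A.~Ca\~nizo, I.~M.~Gamba and C.~Mouhot, A new approach to the creation and propagation of exponential moments in the Boltzmann equation, \emph{Comm. Partial Differential Equations} 38 (2013).

\bibitem{Bob} A.~V.~Bobylev, Moment inequalities for the Boltzmann equation and applications to spatially homogeneous problems, \emph{J. Stat. Phys.} 88 (1997).

\bibitem{CSS} S.~Cameron, L.~Silvestre and S.~Snelson, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem{CS} S.~Cameron and S.~Snelson, Velocity decay estimates for Boltzmann equation with hard potentials, \emph{Nonlinearity} 33 (2020).

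\bibitem{CHJ} C.~Cao, L.-B.~He and J.~Ji, Propagation of moments and sharp convergence rate for inhomogeneous non-cutoff Boltzmann equation with soft potentials, arXiv:2204.01394.

\bibitem{Fou} N.~Fournier, On exponential moments of the homogeneous Boltzmann equation for hard potentials without cutoff, \emph{Comm. Math. Phys.} 387 (2021).

\bibitem{GPV} I.~M.~Gamba, V.~Panferov and C.~Villani, Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation, \emph{Arch. Ration. Mech. Anal.} 194 (2009).

\bibitem{GPT} I.~M.~Gamba, N.~Pavlovi\'c and M.~Taskovi\'c, On pointwise exponentially weighted estimates for the Boltzmann equation, \emph{SIAM J. Math. Anal.} 51 (2019).

\bibitem{GHS} W.~Golding, C.~Henderson and L.~Silvestre, Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations, arXiv:2605.20426.

\bibitem{He} L.-B.~He, Well-posedness of spatially homogeneous Boltzmann equation with full-range interaction, \emph{Comm. Math. Phys.} 312 (2012).

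\bibitem{HST1} C.~Henderson, S.~Snelson and A.~Tarfulea, Classical solutions of the Boltzmann equation with irregular initial data, arXiv:2207.03497.

\bibitem{HST2} C.~Henderson, S.~Snelson and A.~Tarfulea, Decay estimates and continuation for the non-cutoff Boltzmann equation, arXiv:2311.02235.

\bibitem{IL} C.~Imbert and A.~Loher, Conditional appearance of decay for the non-cutoff Boltzmann equation in a bounded domain, arXiv:2501.04368.

\bibitem{IMS} C.~Imbert, C.~Mouhot and L.~Silvestre, Decay estimates for large velocities in the Boltzmann equation without cutoff, \emph{J. \'Ec. polytech. Math.} 7 (2020). Statement numbers refer to arXiv:1804.06135.

\bibitem{IMS2} C.~Imbert, C.~Mouhot and L.~Silvestre, Gaussian lower bounds for the Boltzmann equation without cutoff, \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem{IS1} C.~Imbert and L.~Silvestre, The weak Harnack inequality for the Boltzmann equation without cut-off, \emph{J. Eur. Math. Soc.} 22 (2020).

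\bibitem{IS2} C.~Imbert and L.~Silvestre, Global regularity estimates for the Boltzmann equation without cut-off, \emph{J. Amer. Math. Soc.} 35 (2022).

\bibitem{LLX} H.-G.~Li, W.-X.~Li and C.-J.~Xu, Local well-posedness for the Boltzmann equation with hard potentials, arXiv:2602.19148.

\bibitem{MW} S.~Mischler and B.~Wennberg, On the spatially homogeneous Boltzmann equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16 (1999).

\bibitem{Sil} L.~Silvestre, A new regularization mechanism for the Boltzmann equation without cut-off, \emph{Comm. Math. Phys.} 348 (2016).

\bibitem{Sne} S.~Snelson, Gaussian bounds for the inhomogeneous Landau equation with hard potentials, \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem{Wen} B.~Wennberg, An example of nonuniqueness for solutions to the homogeneous Boltzmann equation, \emph{J. Stat. Phys.} 95 (1999).

\end{thebibliography}

\end{document}
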